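\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Qbar{\overline{\mathbb{Q}}}
\newcommand\Aff{\mathbb{A}}
\newcommand\PP{\mathbb{P}}
\newcommand\calO{\mathcal{O}}
\newcommand\calA{\mathcal{A}}
\newcommand\calE{\mathcal{E}}
\newcommand\calR{\mathcal{R}}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title[A Uniform Isogeny Theorem]{A Uniform Isogeny Theorem over Number Fields of Bounded Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
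\thanks{2020 Mathematics Subject Classification 11G05, 11G10, 11F80, 11J87}

\begin{abstract}
We prove a form of Faltings' isogeny theorem in which the Tate module is replaced by the torsion of one fixed level, and this level depends on the ground field only through its degree. It applies to fibers of any two one-parameter families of abelian varieties, provided the two parameters exceed a fixed power of their heights at a common place above a given place of $\Q$. In particular there is an integer $N$ such that, over every imaginary quadratic field, two elliptic curves with integral $j$-invariants and isomorphic $N$-torsion are isogenous. The same holds over all fields of degree at most $D$ when one of the two integral $j$-invariants has no small conjugate. These are unconditional cases of the weak Frey--Mazur conjecture, uniform in the field. They follow from a new degeneracy theorem for points of bounded degree on covers of a product of two lines.
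\end{abstract}

\maketitle

\section{Introduction} \label{intro}

In 1978, Barry Mazur \cite{Mazur} asked whether two non-isogenous elliptic curves over $\Q$ can have symplectically isomorphic $N$-torsion for some $N \geq 7$. Examples are now known for $N = 7$ \cite{KO} and for primes as large as $17$ (see \cite{CF}), and the Frey--Mazur conjecture predicts that there are none once $N$ is large. Its weak form asks only for a single level $N$ at which an isomorphism $E[N] \cong E'[N]$ of Galois modules forces an isogeny. This would be a uniform version of Faltings' isogeny theorem \cite{Faltings}, and it is open over every number field. By analogy with Merel's theorem on torsion, one may ask further that $N$ depend only on the degree of the field. In this paper we prove this stronger uniformity for curves whose $j$-invariants are large at a common place, and we prove the analogous statement in every dimension. We do not prove the conjecture for all curves; Section \ref{remaining} describes what is left. Our simplest result is the following.

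\begin{theorem} \label{imagintro}
For each prime $\ell$ there is an integer $n$ with the following property. Let $K$ be any imaginary quadratic field, and let $E, E'$ be elliptic curves over $K$ with integral $j$-invariants. If $E[\ell^n] \cong E'[\ell^n]$ as Galois modules, then $E$ and $E'$ are isogenous over $K$.
\end{theorem}

For instance, taking $E'$ to be the conjugate of $E$ shows that such a curve is a $\Q$-curve as soon as its $\ell^n$-torsion is isomorphic to that of its conjugate. Neither $K$ nor the primes of bad reduction are restricted, and the isomorphism need not respect the Weil pairing.

To state the general result, fix an absolute value $|\cdot|$ on $\Qbar$ extending the usual real or $p$-adic absolute value on $\Q$. All number fields are subfields of $\Qbar$. We denote by $h$ the absolute logarithmic height, and put $\log^+ x = \log \max\{1,x\}$.

\begin{definition}
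Let $0 < \kappa \leq 1$. We say $a \in \Qbar$ is \emph{$\kappa$-large} if $\log^+|a| \geq \kappa\, h(a)$.
\end{definition}

\begin{theorem} \label{ellintro}
Let $\ell$ be a prime, $D \geq 1$, and $0 < \kappa \leq 1$. There is an integer $n$, depending only on $\ell, D, \kappa$ and $|\cdot|$, with the following property. Let $[K:\Q] \leq D$, and let $E, E'$ be elliptic curves over $K$ whose $j$-invariants are $\kappa$-large. If $E[\ell^n] \cong E'[\ell^n]$ as Galois modules, then $E$ and $E'$ are isogenous over $K$.
\end{theorem}

No integrality is assumed here. For the real absolute value, the number of $\kappa$-large rational numbers with numerator and denominator at most $B$ has order $B^{2-\kappa}$, and $\kappa$ may be as small as we please. When the $j$-invariants are integral, it is enough to put a condition on one of them:

\begin{corollary} \label{balanced}
Given $\ell$, $D$ and $\kappa$, there is an integer $n$ with the following property. Let $[K:\Q] \leq D$, let $E, E'$ be elliptic curves over $K$ with integral $j$-invariants $j, j'$, and suppose that every complex conjugate of $j$ has modulus at least $\exp(\kappa h(j))$. If $E[\ell^n] \cong E'[\ell^n]$, then $E$ and $E'$ are isogenous over $K$.
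\end{corollary}

For $\kappa < 1$, the condition holds for a set of density one among the integers $j$ of any given field, ordered by their largest conjugate. The integer $j'$ is arbitrary, and may have far greater height than $j$.

The argument is not special to elliptic curves.

\begin{theorem} \label{famintro}
Let $k$ be a number field. For $i = 1,2$, let $X_i$ be a smooth geometrically connected curve over $k$, let $t_i$ be a non-constant regular function on $X_i$, and let $\calA_i \to X_i$ be an abelian scheme of relative dimension $g$. Given $\ell$, $D$ and $\kappa$, there is an integer $n$ with the following property. Let $K \supseteq k$ have degree at most $D$ over $\Q$, and let $x_i \in X_i(K)$ be points with $t_1(x_1)$ and $t_2(x_2)$ both $\kappa$-large. If the fibers of $\calA_1$ at $x_1$ and of $\calA_2$ at $x_2$ have isomorphic $\ell^n$-torsion, then they are isogenous over $K$.
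\end{theorem}

For example, fix a squarefree $f \in \Z[x]$ of degree $2g$. Then a single level detects isogeny between the Jacobians of the smooth curves $y^2 = f(x)(x-a)$ and $y^2 = f(x)(x-b)$, for all integers $a, b$ of all imaginary quadratic fields.

These results rest on the following criterion for the degeneracy of algebraic points. Its essential feature is that the constant $C$ does not depend on the cover.

\begin{theorem} \label{coverintro}
Given $D$, $\kappa$ and $\epsilon > 0$, there is $C = C(D, \kappa, \epsilon)$ with the following property. Let $U \subseteq \Aff^1_\Q$ be a non-empty open set, and let $t_1, t_2$ be the coordinates on $U \times U$. Let $V \to U \times U$ be a connected finite \'etale cover of degree $\Delta$, all of whose ramification indices over $t_1 = \infty$ and $t_2 = \infty$ divide $e$. If $\Delta > Ce^{2+\epsilon}$, then the points $P \in V(\Qbar)$ with $[\Q(P):\Q] \leq D$ and with $t_1(P), t_2(P)$ both $\kappa$-large are not Zariski dense in $V$.
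\end{theorem}

The cover $t_1 = y_1^e$, $t_2 = y_2^e$ shows that the exponent $2$ cannot be lowered. The surfaces that classify pairs of elliptic curves with isomorphic $N$-torsion \cite{KS} have $\Delta$ of order $N^3$ and $e$ of order $N$, so the theorem applies to them.

The closest earlier work is that of Cadoret and Tamagawa \cite{CT1, CT2}. Their uniform open image theorem gives the conclusion of Theorem \ref{famintro}, with no largeness hypothesis, when the pair $(x_1,x_2)$ is confined to a curve. We use their theorem, and our task is to reduce from the surface $X_1 \times X_2$ to a curve. Isogeny estimates \cite{MW} bound the level of a congruence in terms of the heights of the curves, and Frey--Mazur theorems over function fields are proved in \cite{BT, Sajadi}. Runge's method was applied to modular curves by Bilu and Parent \cite{BP}. Its extensions to higher dimension \cite{LevinRunge}, like the theorems of \cite{CZ}, require several divisors at infinity, while the surfaces of \cite{KS} have only two. We work instead at the points where these two divisors meet.

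When the two coordinates have comparable heights, we follow an idea of McKinnon and Roth \cite{MR}: a cover of large degree carries sections that vanish to high order at a point. We pass to bounded degree by symmetric powers, as in \cite{LevinWirsing}. The main difficulty is the case of unbounded ratio of heights, where we work directly with Roth's lemma. The smaller coordinate then plays the part of the first approximation in the Thue--Siegel principle \cite{Bombieri}, as it does in Bennett's hypergeometric treatment of certain special surfaces \cite{Bennett}.

Section \ref{setup} collects the Diophantine tools we need. In Section \ref{covers} we prove Theorem \ref{coverintro}. In Section \ref{families} we deduce Theorem \ref{famintro}. Section \ref{elliptic} treats elliptic curves, and contains the proofs of Theorems \ref{imagintro} and \ref{ellintro} and Corollary \ref{balanced}, along with a degeneracy statement valid at every large level (Theorem \ref{alllevels}). In Section \ref{remaining} we describe the pairs that our method misses.

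\section{Setup and Basic Results} \label{setup}

For a place $w$ of a number field $K$, let $|\cdot|_w$ extend a usual absolute value on $\Q$, and put $n_w = [K_w:\Q_w]/[K:\Q]$. The height of a projective point is $h(x) = \sum_w n_w \log \max_i |x_i|_w$, and the height of a polynomial is that of its vector of coefficients. We write $\|x\| = \max_i |x_i|$ for the norm attached to our fixed absolute value. Liouville's inequality states that
\begin{equation} \label{liouville}
\bigl| \log |a| \bigr| \leq [\Q(a):\Q] \, h(a) \qquad \text{for } a \in \Qbar^*.
\end{equation}
We call a sequence of points of an irreducible variety over $\Q$ \emph{generic} if each proper closed subset contains only finitely many of its terms. There are only countably many closed subsets, so every Zariski dense set contains a generic sequence.

We quote two results. The first is Roth's lemma \cite[Lemma 6.3.7]{BG}.

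\begin{theorem} \label{roth}
Let $Q \in \Qbar[t_1, \ldots, t_r]$ be non-zero and of degree at most $d_i$ in $t_i$, where $d_i \geq 1$. Let $a \in \Qbar^r$ and $0 < \sigma \leq 1/2$, and suppose that
$$d_{i+1}/d_i \leq \sigma \quad (i < r), \qquad d_i\, h(a_i) \geq \sigma^{-1}\bigl(h(Q) + 4rd_1\bigr) \quad (i \leq r).$$
Then $Q(a+u)$ contains a monomial $u_1^{k_1} \cdots u_r^{k_r}$ with $\sum k_i/d_i \leq 2r\sigma^{1/2^{r-1}}$.
\end{theorem}

The second is a special case of a theorem of Evertse and Ferretti \cite[Theorem 1.1]{EF}; see also \cite{FW}.

\begin{theorem} \label{ef}
Let $W$ be a geometrically irreducible projective variety of dimension $q \geq 1$, embedded in a projective space over a number field $k$. Let $\lambda$ be a linear form over $\Qbar$ not vanishing identically on $W$. Then for all $Q \in W(k)$ outside a proper closed subset,
$$\log \frac{\|Q\|}{|\lambda(Q)|} \leq (q+2)\,[k:\Q]\, h(Q).$$
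\end{theorem}

To obtain this from \cite{EF}, complete $\lambda$ to a system of $q+1$ linear forms with no common zero on $W$, and apply the theorem there at the single place of $k$ given by $|\cdot|$, with exponent $q + 3/2$. The other $q$ forms change the inequality by at most a constant, which Northcott's theorem allows us to absorb.

We need a version for points of bounded degree.

\begin{lemma} \label{wirsing}
Let $Y$ be a closed subset of dimension at most $2$ of a projective space over a number field $k$, and let $s$ be a linear form over $\Qbar$. Consider a sequence of points $P \in Y(\Qbar)$ with $[k(P):\Q] \leq D$ and $h(P) \to \infty$, such that $s$ vanishes at no conjugate of any $P$ over $k$. Then infinitely many terms satisfy
$$\log \frac{\|P\|}{|s(P)|} \leq 5D^2 h(P).$$
\end{lemma}

\begin{proof}
We may assume that $\delta = [k(P):k]$ is constant. Let $Q$ be the vector of coefficients of the form $\prod_\tau \bigl(\sum_i \tau(P_i) X_i\bigr)$, where $\tau$ runs over the $k$-embeddings of $k(P)$. It is a $k$-rational point on a fixed variety of dimension at most $2\delta$. By the lemmas of Gauss and Gelfond, $h(Q) = \delta h(P) + O(1)$ and $\|Q\| \asymp \prod_\tau \|\tau P\|$. Evaluating the form at the coefficient vector of $s$ defines a linear form $\lambda$ with $\lambda(Q) = \prod_\tau s(\tau P) \neq 0$. Since $|s(\tau P)| \ll \|\tau P\|$ for each $\tau$, we have $|\lambda(Q)|/\|Q\| \ll |s(P)|/\|P\|$.

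Let $W$ be minimal among the closed sets over $\Qbar$ that contain infinitely many of the $Q$. Then $W$ is irreducible, is defined over $k$, and has dimension between $1$ and $2\delta$. Theorem \ref{ef} bounds the logarithm in question by $(2\delta+2)[k:\Q]\,\delta\, h(P) + O(1)$ for infinitely many terms. This is at most $4D^2h(P) + O(1)$, because $\delta [k:\Q] \leq D$.
\end{proof}

We also use Eisenstein's theorem, in two forms. The classical form says that if $\sum b_\nu z^\nu$ is a Laurent series algebraic over $\Q(z)$, then the $b_\nu$ lie in a number field, and there is an integer $c \geq 2$ such that
\begin{equation} \label{eis}
\text{$c^{|\nu|+1}b_\nu$ is an algebraic integer with all conjugates at most $c^{2|\nu|+2}$.}
\end{equation}
Property \eqref{eis} passes to sums and products of such series in several variables, with $|\nu| = \sum |\nu_i|$ and a larger $c$. It implies convergence with respect to $|\cdot|$ when the variables are small and non-zero. The second form keeps track of the point of expansion.

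\begin{lemma} \label{eislocal}
Let $\Phi \in \Z[T,Y]$ be monic in $Y$ with non-zero discriminant. There is $c = c(\Phi)$ with the following property. Suppose that $a \in \Qbar$ is not a root of the discriminant, that $y = \sum y_n u^n$ satisfies $\Phi(a+u, y) = 0$, and that $K$ is a number field containing $a$ and $y_0$. Then all $y_n$ lie in $K$, and there are $B_w \geq 1$ with
$$|y_n|_w \leq B_w^{n+1} \quad (n \geq 0), \qquad \sum_w n_w \log B_w \leq c\,(h(a)+1).$$
\end{lemma}

\begin{proof}
Put $\delta = \Phi_Y(a,y_0) \neq 0$. Then
$$\delta^{-2}\Phi(a + \delta^2 X, y_0 + \delta W) = W - \sum_{2p+q \geq 2} \psi_{pq}X^pW^q,$$
where the finitely many $\psi_{pq}$ are fixed integer polynomials in $a$ and $y_0$. Let $W = \sum_{n \geq 1} w_nX^n$ make this expression vanish, so that $y_n = \delta^{1-2n}w_n$ for $n \geq 1$. By induction, $w_n$ is a polynomial in the $\psi_{pq}$ of degree at most $2n-1$ with non-negative integer coefficients. These coefficients have sum at most $c_0^n$, for some $c_0 \geq 1$, since setting all the $\psi_{pq}$ equal to $1$ gives a convergent series. We may therefore take $B_w = \max_{p,q}\{1, |y_0|_w, |\delta|_w^{-1}, |\psi_{pq}|_w\}^4$, multiplied by $c_0$ when $w$ is archimedean. Finally, $y_0$, $\delta$ and the $\psi_{pq}$ all have height $O(h(a)+1)$.
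\end{proof}

\section{Results for covers of a product} \label{covers}

In this section we prove Theorem \ref{coverintro}, and we keep its notation. We begin by expressing the functions on $V$ through algebraic functions of one variable.

\begin{lemma} \label{split}
There is $\Phi \in \Z[T,Y]$, monic in $Y$ with non-zero discriminant, whose roots all lie in $\Qbar((T^{-1/e}))$, and such that $\Q(V)$ embeds over $\Q(t_1,t_2)$ in the splitting field of $\Phi(t_1,Y)\Phi(t_2,Y)$.
\end{lemma}

\begin{proof}
Over $\Qbar$, the fundamental group of $U \times U$ is $\pi_1(U) \times \pi_1(U)$. Each factor acts on a fiber of $V$, and the intersection of the two kernels defines a Galois cover $U' \to U_{\Qbar}$. The $e$th power of an inertia generator at $\infty$ lies in both kernels, so the ramification index of $U'$ at $\infty$ divides $e$. By construction $V$ splits completely over $U' \times U'$. Let $y$ be a primitive element of $\Qbar(U')$ over $\Qbar(T)$ that is integral over $\Z[T]$. Then $\Q(V)$ embeds in $\Q(\theta, t_1, t_2, y(t_1), y(t_2))$ for some algebraic integer $\theta$. Take for $\Phi$ the least common multiple of the minimal polynomials of $y$ and $\theta$ over $\Q(T)$. The conjugates of $y$ generate covers conjugate to $U'$, which have the same ramification index at $\infty$.
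\end{proof}

Write $t_i = z_i^{-e}$, and let $\calR$ be the ring generated over $\Z$ by $t_1$, $t_2$ and the roots of $\Phi(t_1,Y)\Phi(t_2,Y)$. Its elements are Laurent series in $z_1, z_2$ satisfying \eqref{eis}. Its fraction field is Galois over $\Q(t_1,t_2)$, and so receives $\Delta$ embeddings $\iota$ of $\calO(V)$ over $\Q[t_1,t_2]$. Choose a non-zero $b \in \Z[t_1,t_2]$ such that all their images lie in $\calR' = (\calR \otimes \Q)[1/b]$.

Suppose from now on that the points in Theorem \ref{coverintro} are dense, and choose a generic sequence of them. For a term $P$, put $a_i = t_i(P)$ and $h_i = h(a_i)$, and choose $\zeta_i$ with $\zeta_i^{-e} = a_i$. By Northcott's theorem $h_1, h_2 \to \infty$. After discarding finitely many terms, \eqref{liouville} and $\kappa$-largeness give
\begin{equation} \label{size}
\kappa h_i \leq \log|a_i| \leq Dh_i,
\end{equation}
and so $\zeta_i \to 0$. We may also assume that $b(a_1,a_2) \neq 0$, that neither $a_i$ is a root of the discriminant of $\Phi$, and that summing series at $(\zeta_1, \zeta_2)$ defines a homomorphism on $\calR'$.

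The embeddings $\iota$ give $\Delta$ sections of the pullback of $V$ to $\Spec \calR'$. They are distinct, and hence disjoint, since the cover is \'etale and $\Spec \calR'$ is connected. So every point of $V$ above $(a_1,a_2)$ is obtained by composing some $\iota$ with summation at $(\zeta_1,\zeta_2)$. Passing to a subsequence, we may assume that the same $\iota$ gives $P$ for every term, and we use it to regard $\calO(V)$ as a subring of $\calR'$. Thus for $f \in \calO(V) \cap \calR$, the value $f(P)$ is the sum of the series $f$ at $(\zeta_1, \zeta_2)$.

Let $k = \calO(V) \cap \Qbar$ be the field of constants of $V$. It lies in each $\Q(P)$, and therefore
$$\Delta_0 := \Delta/[k:\Q] \geq \Delta/D.$$
The ring $\calO(V) \otimes_k \Qbar$ is a domain, integral of rank $\Delta_0$ over the coordinate ring of $(U \times U)_{\Qbar}$. Hence it maps injectively to the fraction field of $\Qbar[[z_1,z_2]]$. Clearing denominators, we may choose
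$$f_1 = 1, f_2, \ldots, f_{\Delta_0} \in \calO(V) \cap \calR,$$
linearly independent over $\Qbar(t_1,t_2)$ as series. Let $k'$ be the field generated by their coefficients. Letting $\Gal(\Qbar/\Q)$ act on coefficients, we see that distinct embeddings of $k'$ give distinct embeddings of $\Q(V)$ over $\Q(t_1,t_2)$. Thus
\begin{equation} \label{coefffield}
[k':\Q] \leq \Delta.
\end{equation}

We treat separately the cases where $h_2/h_1$ has a finite non-zero limit and where it tends to infinity.

\begin{proposition} \label{comparable}
Let $A = \lceil 40D^2/\kappa \rceil$. If $\Delta_0 > (A+2)^2e^2$, then $h_2/h_1$ does not converge to a limit in $(0,\infty)$.
\end{proposition}

\begin{proof}
Suppose it does. Fix positive integers $n_1, n_2$ with $n_1/n_2$ close to the limit, and put $H = n_1h_1 + n_2h_2$. Then $n_ih_i \geq H/3$ for all but finitely many terms. Take the $n_i$ so large that every exponent of $z_i$ in every $f_l$ is at least $-en_i$, and that $h(f_1(P) : \cdots : f_{\Delta_0}(P)) \leq H + O(1)$.

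There are more than $\Delta_0n_1n_2$ functions $f_l\,t_1^{p_1}t_2^{p_2}$ with $0 \leq p_i \leq n_i$. Each has the form $z_1^{-2en_1}z_2^{-2en_2}\sum_{\nu_1, \nu_2 \geq 0} b_\nu z^\nu$. The vanishing of all $b_\nu$ with $\nu_1 < (A+2)en_1$ and $\nu_2 < (A+2)en_2$ amounts to $(A+2)^2e^2n_1n_2$ linear conditions. So some non-trivial $\Qbar$-linear combination $s$ of these functions satisfies
$$s = z_1^{-2en_1}z_2^{-2en_2}\left(z_1^{(A+2)en_1}s_1 + z_2^{(A+2)en_2}s_2\right),$$
where $s_1, s_2$ are convergent power series. By \eqref{size},
$$\log|s(P)| \leq 2DH - \kappa AH/3 + O(1) \leq -11D^2H + O(1).$$

Let $P^*$ be the projective point with coordinates $f_l(P)a_1^{p_1}a_2^{p_2}$. These include $1, a_1, a_2$, so $\|P^*\| \geq 1$ and $h(P^*) \to \infty$. Moreover $h(P^*) \leq 2H + O(1)$, and $P^*$ lies on a fixed surface over $k$. Since $s$ is a non-zero function on the irreducible variety $V \times_k \Qbar$ and our sequence is generic, only finitely many $P$ have a conjugate over $k$ at which $s$ vanishes. Lemma \ref{wirsing} now gives $\log|s(P)| \geq -10D^2H - O(1)$ for infinitely many terms, a contradiction.
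\end{proof}

When $h_2/h_1$ is unbounded, no fixed pair $n_1, n_2$ will do. We let the degrees depend on the points, and we use several points at once in order to make the auxiliary function rational.

\begin{proposition} \label{unbalanced}
Let $m \geq 2$, $r = 2m$, and $A = \lceil 20rD^m/\kappa \rceil$. If $\Delta_0^m \geq 2\Delta\,(A+2)^re^r$, then $h_2/h_1$ does not tend to $\infty$.
\end{proposition}

\begin{proof}
Suppose it does. We will choose first a small $\eta \in (0,1)$ and then a large $M$. The letter $c$ denotes constants greater than $1$, not always the same, that depend only on $V$, $\Phi$, the $f_l$, $e$, $m$, $A$ and $|\cdot|$.

Given $M$, take terms $P_1, \ldots, P_m$ of the sequence, and write $a_{2j-1}, a_{2j}$ for the coordinates of $P_j$, numbering the $h_i$ and $\zeta_i$ accordingly. We may choose these terms so that
$$h_1 \geq M, \qquad h_{i+1} \geq Mh_i \quad (1 \leq i < r).$$
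Let $H$ be large in terms of these points, and put $n_i = \lfloor H/h_i \rfloor$. Then $H/2 \leq n_ih_i \leq H$ and $n_r \leq \cdots \leq n_1 \leq H/M$.

\smallskip
\emph{Step 1: the auxiliary function.} Take variables $z_1, \ldots, z_r$ and put $t_i = z_i^{-e}$. For $\mathbf{l} = (l_1, \ldots, l_m)$, let $f_{\mathbf{l}} = \prod_j f_{l_j}(z_{2j-1}, z_{2j})$. The factors involve disjoint sets of variables, so these $\Delta_0^m$ series are linearly independent over $\Qbar(t_1, \ldots, t_r)$. Consider
$$F = \sum_{\mathbf{l}} G_{\mathbf{l}}(t_1, \ldots, t_r)f_{\mathbf{l}} = \prod_i z_i^{-2en_i}\sum_{\nu \geq 0} F_\nu z^\nu,$$
where $G_{\mathbf{l}}$ has integer coefficients and degree at most $n_i$ in $t_i$. We require that
\begin{equation} \label{vanish}
F_\nu = 0 \quad \text{whenever $\nu_i < (A+2)en_i$ for all $i$.}
\end{equation}
These are $(A+2)^re^r\prod n_i$ linear equations over $k'$. Using \eqref{eis}, \eqref{coefffield} and an integral basis of $k'$, we may replace each by at most $\Delta$ equations with integer coefficients of size at most $c^{n_1}$. The number of unknowns is $\Delta_0^m\prod(n_i+1)$, which by hypothesis is at least twice the number of equations. By Siegel's lemma \cite[Lemma 2.9.1]{BG}, there is a solution $F \neq 0$ in which the coefficients of the $G_{\mathbf{l}}$ have size at most $c^{n_1}$. By \eqref{eis} again,
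\begin{equation} \label{coeffs}
|F_\nu| \leq c^{n_1 + |\nu|}.
\end{equation}

\smallskip
\emph{Step 2: a non-zero Taylor coefficient.} Let $\calR_m$ be the ring generated by the $m$ copies of $\calR$. Its fraction field is Galois over $\Q(t_1, \ldots, t_r)$, with group $\Gamma$ say, and the invariants of $\calR_m$ are $\Z[t_1, \ldots, t_r]$. Put $Q = \prod_{\gamma \in \Gamma}\gamma F \neq 0$. This is the value at $X_{\mathbf{l}} = G_{\mathbf{l}}$ of the fixed form $\prod_\gamma \bigl(\sum X_{\mathbf{l}}\, \gamma f_{\mathbf{l}}\bigr)$, whose coefficients lie in $\Z[t_1, \ldots, t_r]$. Hence $Q$ is a polynomial of degree at most $d_i := 2|\Gamma|n_i$ in $t_i$, and $h(Q) \leq cn_1$. We have
$$d_{i+1}/d_i \leq 2/M, \qquad d_ih_i \geq H, \qquad h(Q) + 4rd_1 \leq cH/M.$$
So Theorem \ref{roth} applies with $\sigma = c/M$. If $M$ is large in terms of $\eta$, then $Q(a+u)$ contains a monomial $u_1^{k_1}\cdots u_r^{k_r}$ with
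\begin{equation} \label{index}
\sum_i k_i/n_i \leq \eta.
\end{equation}

Substituting $z_i = \zeta_i(1 + u_i/a_i)^{-1/e}$ gives a homomorphism from $\calR_m$ to power series in $u_1, \ldots, u_r$, which sends $t_i$ to $a_i + u_i$. Since $F$ divides $Q$ in $\calR_m$, the image of $F$ also contains a monomial satisfying \eqref{index}. We now let $k_1, \ldots, k_r$ be the exponents of this monomial, and $\beta \neq 0$ its coefficient. Because $V$ is \'etale over $U \times U$, the substitution sends $f_{l_j}(z_{2j-1},z_{2j})$ to the Taylor series of $f_{l_j}$ at $P_j$, which has coefficients in $\Q(P_j)$. Therefore $[\Q(\beta):\Q] \leq D^m$.

\smallskip
\emph{Step 3: a lower bound.} Each $f_{\mathbf{l}}$ is a fixed integer polynomial in the $t_i$ and the roots of the $\Phi(t_i,Y)$. Under the substitution, a root of $\Phi(t_i,Y)$ becomes a power series in $u_i$ alone, to which Lemma \ref{eislocal} applies. Work in a number field containing the coefficients of all these series. Let $B_{i,w}$ be the product of $\max\{1,|a_i|_w\}$ and the numbers $B_w$ attached to the roots of $\Phi(t_i,Y)$. Then $\sum_w n_w\log B_{i,w} \leq ch_i$. Expanding $F$ and using $k_i \leq n_1$, we find
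$$|\beta|_w \leq \prod_i \max\{1,|a_i|_w\}^{n_i}B_{i,w}^{k_i+c}$$
at finite places, and the same bound multiplied by $c^{n_1}$ at archimedean places. By \eqref{index} we have $\sum k_ih_i \leq \eta H$, and so
$$h(\beta) \leq \sum_i n_ih_i + c\sum_i (k_i+1)h_i + cn_1 \leq (r + c\eta + c/M)H + ch_r.$$
This is at most $(r+1)H$ when $\eta$ is small and $M$ and $H$ are large. By \eqref{liouville},
\begin{equation} \label{lower}
\log|\beta| \geq -(r+1)D^mH.
\end{equation}

\smallskip
\emph{Step 4: an upper bound.} Making the substitution term by term gives
$$\beta = \sum_\nu F_\nu\prod_i \zeta_i^{\nu_i - 2en_i}\binom{2n_i - \nu_i/e}{k_i}a_i^{-k_i}.$$
Here $|a_i| \geq 1$, and the binomial coefficient has absolute value at most $c^{n_1+\nu_i}$, whether or not $|\cdot|$ is archimedean. By \eqref{vanish} and \eqref{coeffs},
$$|\beta| \leq c^{n_1}\prod_i|a_i|^{2n_i}\sum_\nu\prod_i (c|\zeta_i|)^{\nu_i},$$
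where the sum is over those $\nu \geq 0$ with $\nu_i \geq Aen_i$ for at least one $i$. If $M$ is large, then \eqref{size} gives $2c|\zeta_i| \leq |\zeta_i|^{1/2}$, and the sum is at most $2^r\max_i|a_i|^{-An_i/2}$. By \eqref{size} we also have $\kappa H/2 \leq n_i\log|a_i| \leq DH$. Hence, for large $M$ and $H$,
$$\log|\beta| \leq H + 2rDH - \kappa AH/4 \leq -(3rD^m - 1)H.$$
This contradicts \eqref{lower}.
\end{proof}

\begin{remark}
The product structure is used in Step 3. By Lemma \ref{split}, each derivative in $t_i$ contributes $O(h_i)$ to the height of $\beta$. For a cover branched along an arbitrary plane curve, a derivative in $t_1$ could contribute as much as $h_2$, and the argument would fail.
\end{remark}

\begin{proof}[Proof of Theorem \ref{coverintro}]
Choose $m \geq 2$ with $2m/(m-1) \leq 2+\epsilon$. Since $\Delta_0 \geq \Delta/D$, there is $C = C(D,\kappa,\epsilon)$ such that $\Delta > Ce^{2+\epsilon}$ implies the hypotheses of both Propositions \ref{comparable} and \ref{unbalanced}. Suppose the points are dense. Passing to a subsequence, and exchanging $t_1$ and $t_2$ if necessary, we may assume that $h_2/h_1$ tends to a limit in $[1,\infty]$. The two propositions exclude every such limit.
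\end{proof}

\section{Results for families of abelian varieties} \label{families}

We adopt the notation of Theorem \ref{famintro}, and put $X = X_1 \times_k X_2$. Let $T_1, T_2$ be the $\ell$-adic Tate modules of $\calA_1, \calA_2$ at a geometric point of $X$. Denote by
$$\Pi^{\rm geo} \subseteq \Pi \subseteq \GL(T_1) \times \GL(T_2)$$
the images of the geometric and arithmetic fundamental groups of $X$. A point $x \in X(K)$ gives a homomorphism $\Gal(\Qbar/K) \to \Pi$, defined up to conjugacy, which describes the Galois action on the Tate modules of the two fibers. We write $G_{x,K}$ for its image.

We use two facts about the $\ell$-adic representation attached to an abelian scheme over a smooth geometrically connected curve over a number field. First, the Lie algebra of its geometric monodromy group is perfect; this follows from Deligne's semisimplicity theorem (see \cite[Section 5]{CT1}). Second, the theorem of Cadoret and Tamagawa \cite[Theorem 1.1]{CT2} therefore applies. It says that, with finitely many exceptions, the Galois images at the closed points of degree at most $D$ are open subgroups of bounded index in the arithmetic monodromy group.

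\begin{lemma} \label{compact}
Let $G$ be a closed subgroup of $\GL(T_1) \times \GL(T_2)$. Then $G$ has only finitely many open subgroups of any given index. Moreover, there is $n(G)$ such that if $T_1/\ell^nT_1 \cong T_2/\ell^nT_2$ as $G$-modules for some $n \geq n(G)$, then $T_1 \cong T_2$ as $G$-modules.
\end{lemma}

\begin{proof}
A compact $\ell$-adic Lie group is topologically finitely generated, which gives the first assertion. The $G$-isomorphisms modulo $\ell^n$ form an inverse system of finite sets. If none of these sets is empty, then $T_1 \cong T_2$ and we take $n(G) = 1$. Otherwise they are empty for all large $n$.
\end{proof}

\begin{lemma} \label{finiteimages}
Let $Z \subseteq X$ be closed, and suppose that $\dim Z \leq 1$ or that $\Pi^{\rm geo}$ is finite. Then the groups $G_{x,K}$ with $x \in Z(K)$ and $[K:\Q] \leq D$ fall into finitely many conjugacy classes in $\Pi$.
\end{lemma}

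\begin{proof}
If $\Pi^{\rm geo}$ is finite, then $G_{x,K}$ has index at most $D|\Pi^{\rm geo}|$ in $\Pi$, and Lemma \ref{compact} applies. Suppose that $\dim Z \leq 1$. After removing finitely many points, $Z$ is a disjoint union of smooth curves, each geometrically connected over its field of constants. Apply the theorem of Cadoret and Tamagawa to $\calA_1 \times \calA_2$ on each of them. If $x$ lies on one of these curves and outside a certain finite set of closed points, then $G_{x,K}$ is conjugate to a subgroup of bounded index in the monodromy group of that curve. At each of the finitely many other closed points of $Z$ of degree at most $D$, it has index at most $D$ in the Galois image at that point. We conclude by Lemma \ref{compact}.
\end{proof}

Call $x = (x_1,x_2) \in X(\Qbar)$ a \emph{congruence point of level $N$} if $t_1(x_1)$ and $t_2(x_2)$ are $\kappa$-large, and there is $K \supseteq k$ with $[K:\Q] \leq D$ such that $x \in X(K)$ and the two fibers have isomorphic $N$-torsion over $K$.

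\begin{proposition} \label{degenerate}
There are an integer $n_0$ and a closed set $Z \subseteq X$ satisfying the hypothesis of Lemma \ref{finiteimages}, such that $Z$ contains every congruence point of level $\ell^{n_0}$.
\end{proposition}

\begin{proof}
If $\Pi^{\rm geo}$ is finite, take $Z = X$. Otherwise we may assume that $\calA_1$ has infinite geometric monodromy group. Its Lie algebra is perfect and non-zero, so has dimension at least $3$. The exponential map is an isometry near $0$, and hence the image of this group modulo $N = \ell^n$ has order at least $c_1N^3$, with $c_1 > 0$ independent of $n$.

Regard $X_1$ and $X_2$ as schemes over $\Q$, and choose a non-empty open $U \subseteq \Aff^1_\Q$ over which $t_1$ and $t_2$ are finite and \'etale. Let $X^\circ \subseteq X$ be the inverse image of $U \times U$. Let $I_N \to X^\circ$ be the finite \'etale scheme of group isomorphisms $\calA_1[N] \to \calA_2[N]$, and let $V$ be one of its connected components. Then $V$ is a finite \'etale cover of $U \times U$. The geometric monodromy group of $\calA_1[N]$ acts freely on a fiber of $I_N$, so $V$ has degree $\Delta \geq c_1N^3$.

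A ramification index of $V$ over $t_i = \infty$ is the order of a pole of $t_i$ multiplied by a divisor of the order of the local monodromy of $\calA_i[N]$ at that pole. Every element of $\GL_{2g}(\Z/N\Z)$ has order dividing $N|\GL_{2g}(\Z/\ell\Z)|$. So we may take $e = c_2N$, with $c_2$ independent of $n$.

Now choose $n = n_0$ so large that $c_1N^3 > C(D,\kappa,1/2)(c_2N)^{5/2}$. A congruence point of level $N$ in $X^\circ$ lifts to a point of $I_N$ of degree at most $D$. By Theorem \ref{coverintro}, these lifts are dense in no component of $I_N$. Since $X \setminus X^\circ$ has dimension at most $1$, the congruence points lie in a closed set of dimension at most $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{famintro}]
Take $n_0$ and $Z$ from Proposition \ref{degenerate}, and let $G_1, \ldots, G_q$ represent the conjugacy classes in Lemma \ref{finiteimages}. Put $n = \max\{n_0, n(G_1), \ldots, n(G_q)\}$. Suppose that $x = (x_1,x_2)$ and $K$ are as in the theorem, and that the fibers have isomorphic $\ell^n$-torsion. Then $x \in Z(K)$, so $G_{x,K}$ is conjugate to some $G_i$. By Lemma \ref{compact}, the Tate modules of the two fibers are isomorphic as $\Gal(\Qbar/K)$-modules. By Faltings' theorem \cite{Faltings}, the fibers are isogenous over $K$.
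\end{proof}

\section{Results for elliptic curves} \label{elliptic}

Let $U = \Aff^1_\Q \setminus \{0,1728\}$, and let $\calE \to U$ be the family
$$y^2 = x^3 - 3t(t-1728)x - 2t(t-1728)^2,$$
whose $j$-invariant is $t$. An elliptic curve with $j \neq 0, 1728$ is a quadratic twist of a fiber of $\calE$. For this family, degeneracy holds at every large level, and not only at powers of $\ell$.

\begin{theorem} \label{alllevels}
There is $N_0 = N_0(D,\kappa)$ such that the following holds for every $N \geq N_0$. Consider the pairs $E, E'$ of elliptic curves, over a field of degree at most $D$, with $\kappa$-large $j$-invariants and with $E[N] \cong E'[N]$. Then the points $(j(E), j(E'))$ lie on finitely many plane curves.
\end{theorem}

\begin{proof}
We may ignore the lines on which a coordinate is $0$ or $1728$. After an extension of degree at most $4$, both curves are then fibers of $\calE$. So the pair gives a point of degree at most $4D$ on the scheme $I_N \to U \times U$ formed with $\calA_1 = \calA_2 = \calE$. The geometric monodromy group of $\calE[N]$ maps onto $\SL_2(\Z/N\Z)/\{\pm 1\}$, and so each component of $I_N$ has degree at least $N^3/4$. The local monodromy at $\infty$ is unipotent up to sign, so we may take $e = 2N$. Theorem \ref{coverintro} applies as soon as $N^3/4 > C(4D,\kappa,1/2)(2N)^{5/2}$.
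\end{proof}

Theorem \ref{famintro}, applied to $\calE$, gives an isogeny only over a field that trivializes the twists. To obtain one over $K$, we go back to its proof.

\begin{proof}[Proof of Theorem \ref{ellintro}]
Write $E_1 = E$ and $E_2 = E'$, and take $k = \Q$ and $X_1 = X_2 = U$, with $t_i$ the coordinate. If $j(E_i) \neq 0, 1728$, let $\calA_i = \calE$ and $x_i = j(E_i)$. Otherwise let $\calA_i$ be the constant family $y^2 = x^3+1$ or $y^2 = x^3+x$ with the same $j$-invariant as $E_i$, and let $x_i = 1$, which is $\kappa$-large. There are nine possible pairs $\calA_1, \calA_2$, and it suffices to treat one pair at a time.

Each $E_i$ is a twist of the fiber of $\calA_i$ at $x_i$, and becomes isomorphic to it over an extension of degree at most $6$. So $x = (x_1,x_2)$ is a congruence point of level $\ell^n$, with $36D$ in place of $D$. If $n$ is large, then Proposition \ref{degenerate} and Lemma \ref{finiteimages} show that, after conjugation in $\Pi$, the group $G = G_{x,K}$ belongs to a fixed finite list.

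Let $\Omega \subset \GL(T_1) \times \GL(T_2)$ be the product of the geometric automorphism groups of the two fibers. Each factor is $\{\pm 1\}$ or the automorphism group of a constant family. Hence $\Omega$ is finite, independent of $x$, and normalized by $\Pi$. The Galois action on the Tate modules of $E_1$ and $E_2$ differs from the action for the fibers by a cocycle with values in $\Omega$, which is trivial on a subgroup of index at most $36$. Its image $G'$ is therefore a closed subgroup of $\Omega G$ containing a subgroup of index at most $36$ in $G$. By Lemma \ref{compact}, there are only finitely many possibilities for $G'$. If $n \geq n(G')$ for each of them, then $E_1$ and $E_2$ have isomorphic Tate modules, and they are isogenous over $K$ by \cite{Faltings}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{imagintro} and Corollary \ref{balanced}]
Take $|\cdot|$ archimedean. An integer $a$ of an imaginary quadratic field has $h(a) = \log^+|a|$, so Theorem \ref{imagintro} is the case $D = 2$, $\kappa = 1$ of Theorem \ref{ellintro}.

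The height of any algebraic integer is the average of $\log^+$ of the moduli of its conjugates, so its largest conjugate is $1$-large. In Corollary \ref{balanced}, apply an automorphism of $\Qbar$ to $K$, $E$ and $E'$ that takes $j'$ to its largest conjugate. The image of $j$ is $\kappa$-large by hypothesis, and Theorem \ref{ellintro} applies.
\end{proof}

\section{The remaining pairs} \label{remaining}

The level in Theorem \ref{ellintro} must depend on $D$, since any two elliptic curves over $\Q$ have isomorphic $N$-torsion over a field of degree at most $N^8$. Our proof does not compute this level, because the exceptional curves in Theorem \ref{coverintro} are obtained ineffectively. Nor does it show that every large prime level forces an isogeny, since the curves in Theorem \ref{alllevels} depend on $N$.

For integral $j$-invariants, the first fields not completely covered are the real quadratic ones. There the possible exceptions have a very particular shape.

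\begin{proposition}
Given $\ell$ and $\kappa$, there is $n$ with the following property. Let $E, E'$ be elliptic curves over a real quadratic field $K$, with integral $j$-invariants $j, j'$. Suppose that $E[\ell^n] \cong E'[\ell^n]$ but that $E$ and $E'$ are not isogenous over $K$. Then the real embeddings of $K$ can be labeled $\tau, \tau'$ so that
$$\log^+|\tau'(j)| < \kappa h(j) \qquad \text{and} \qquad \log^+|\tau(j')| < \kappa h(j').$$
\end{proposition}

\begin{proof}
Choose $\tau$ with $\tau(j)$ $1$-large, and $\tau'$ with $\tau'(j')$ $1$-large. Take $n$ as in Theorem \ref{ellintro} with $D = 2$. Then neither $\tau(j')$ nor $\tau'(j)$ is $\kappa$-large, and in particular $\tau \neq \tau'$.
\end{proof}

For such a pair, the corresponding point of $I_N$ approaches one divisor at infinity at each place, but is not close to their intersection at either. The expansions of Section \ref{covers} are then unavailable. We expect that these pairs behave like the others, and we record this as a special case of the Frey--Mazur conjecture in bounded degree.

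\begin{conjecture}
For each prime $\ell$ and each $D \geq 1$ there is $n$ such that, over any number field of degree at most $D$, elliptic curves with integral $j$-invariants and isomorphic $\ell^n$-torsion are isogenous.
\end{conjecture}

\end{document}
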